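# A Pohozaev nonexistence theorem in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u\not\equiv0$ solve $-\Delta u=f(u)$ with zero boundary values on a bounded simply connected planar domain of inradius $R$, where $sf(s)>0$ for $s\neq0$. We prove that $(f^2/F)\,e^{-sf/(2F)}\ge c/R^2$ at some value $s$ of $u$. Here $F$ is the primitive of $f$ and $c$ is an absolute constant. This gives nonexistence for small parameters at supercritical exponential growth and at the borderline growth $e^{s^2}/s$. We also prove small-parameter uniqueness for the supercritical Gelfand problem, and an explicit bound for positive solutions in terms of their Morse index on all smooth bounded domains.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded domain with inradius $R$. We study solutions $u\in C^2(\Omega)\cap C(\overline\Omega)$ of
$$-\Delta u=\lambda f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega, \tag{$P_\lambda$}$$
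where $\lambda>0$. We write $F(s)=\int_0^sf$.

In dimension $N\ge3$, Pohozaev's identity excludes large solutions on star-shaped domains when $f$ is supercritical and $\lambda$ is small. The proof uses the term $(N-2)\int|\nabla u|^2$, which vanishes in the plane. We settle the corresponding planar problem, where the critical growth is $e^{s^2}$.

### Previous results

* **Borderline growth.** De Figueiredo and Ruf [FR], following Atkinson and Peletier [AP], proved that on the disc there is no positive solution for a class of nonlinearities behaving like a small multiple of $e^{s^2}/s$. The proof is an ODE argument.
* **Supercritical growth.** Kumagai [K1] proved that on the disc the Gelfand problem has no unstable solution for small $\lambda$, provided $\limsup_{s\to\infty}(F\log F/f)'<\frac12$. See also [MM, N]. In [K2] he points out that this is known only for the disc and raises the problem for general domains.
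* **Morse index.** Solutions of bounded Morse index are uniformly bounded on the disc under the same condition [K1]. On strictly convex domains this is known for convex $f$ with $f\log f\le Cf'$, which forces doubly exponential growth [K2].
* **Energy bounds.** On a fixed smooth simply connected domain, mass or energy bounds for positive solutions are due to Battaglia [B] and, for $s^{p-1}e^{s^p}$ with $p\le2$, to Hu–Wu–Zou [HWZ] and Chen–Luo–Peng–Zhong [CLPZ]. These equations do have large solutions for small $\lambda$.

### New results

Define
$$Q_f(s)=\frac{f(s)^2}{F(s)}\exp\Big(-\frac{s f(s)}{2F(s)}\Big),\qquad\text{so that}\qquad Q_{\lambda f}=\lambda Q_f .$$

**Theorem 1.** *There is an absolute constant $c_0>0$ with the following property. Let $\Omega$ be bounded and simply connected, and let $f\in C^1(\mathbb R)$ satisfy $sf(s)>0$ for $s\ne0$. Then every solution $u\not\equiv0$ of $(P_\lambda)$ satisfies*
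$$\lambda R^2\sup_{\{u\ne0\}}Q_f(u)\ge c_0 .$$
*In particular, if $Q_f$ is bounded, then $u\equiv0$ is the only solution for $\lambda R^2<c_0/\sup Q_f$.*

Nothing is assumed about the regularity of $\partial\Omega$, or about the sign, energy or index of $u$.

The function $Q_f$ is always bounded near $0$, because $f^2=2\int_0^sff'\le CF$ there. It is bounded at infinity in the following two cases.

* **Supercritical growth:** $sf\ge pF\log F$ for large $|s|$, with $p>2$. Putting $t=sf/F$, we get $Q_f\le s^{-2}t^2e^{-(1/2-1/p)t}\le Cs^{-2}$. An example is $f(s)=se^{|s|^p}$ with $p>2$.
* **Borderline growth:** for $f(s)=s(1+s^2)^{(a-1)/2}e^{s^2}$ we have $sf/(2F)=s^2+O(1)$, so $Q_f\asymp|s|^{a+1}$. This is bounded exactly when $a\le-1$.

The threshold is sharp: for $a>-1$, nontrivial solutions exist for all small $\lambda$ on every smooth domain [A, FMR]. Simple connectivity cannot be dropped, since these examples have positive radial solutions on annuli for all small $\lambda$.

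For $f(s)=s$, Theorem 1 is the Makai–Hayman inequality $\lambda_1R^2\ge c$. For $f(s)=|s|^{p-1}s$ it gives $\liminf_{p\to\infty}\|u\|_\infty\ge\sqrt e$, the exact limit for ground states [AG]. Hence the factor $\frac12$ in the exponent of $Q_f$ cannot be increased.

The remaining results allow $f(0)>0$. They assume:

**(S)** $f\in C^1[0,\infty)$, $f>0$ on $(0,\infty)$, and there are $p>2$ and $s_0\ge1$ such that $F(s_0)\ge e$ and $sf\ge pF\log F$ on $[s_0,\infty)$.

Under (S), $s^{-p}\log F(s)$ is nondecreasing on $[s_0,\infty)$, and $f/F\to\infty$.

**Theorem 2 (Harnack-type estimate).** *Assume (S). There is $L=L(p)\geq 1$ such that, if $u\ge0$ solves $-\Delta u=\lambda f(u)$ in the disc $B_4$, and*
$$\beta\ge s_0,\qquad \int_{B_4}u\le\beta,\qquad \lambda F(L\beta)\le1,$$
*then $u(0)\le L\beta$.*

**Theorem 3 (Gelfand problem).** *Assume (S). There is $c(f)>0$ such that $(P_\lambda)$ has at most one nonnegative solution whenever $\Omega$ is bounded and simply connected and $\lambda R^2\le c(f)$.*

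Let $\operatorname{ind}u$ be the number of negative Dirichlet eigenvalues of $-\Delta-\lambda f'(u)$.

**Theorem 4 (Morse index).** *Let $\Omega$ be any smooth bounded domain. Assume (S), $f'\ge0$, and $f^2\le AFf'$ on $[s_0,\infty)$ for some $A$. There are $C$ and $\gamma_0$, depending on $\Omega$ and $f$, such that every positive solution with $\lambda\le1$ and $\|u\|_\infty\ge\gamma_0$ satisfies*
$$\log\frac1\lambda+\log\|u\|_\infty\le C(1+\operatorname{ind}u).$$

Any bounded range of $\lambda$ reduces to $\lambda\le1$ by rescaling $f$. The condition $f^2\le AFf'$ is automatic for convex $f$ satisfying the other hypotheses, since then $f^2-f(0)^2\le2Ff'$.

Theorem 3 answers the question in [K2] for all bounded simply connected domains. Theorem 4 covers the nonlinearities of [K1] and [K2], including $e^{s^p}$ with $p>2$, on all smooth bounded domains.

### Method and credit

The idea of bounding the mass by the Morse index, used for Theorem 4, comes from the blow-up analysis of Battaglia and Reyes-Sánchez [BR, §4] for a prescribed curvature problem. They assume no mass bound and work at points that need not be maxima. A local Pohozaev identity determines each concentrated mass, and annular cut-offs show that unbounded mass forces unbounded Morse index.

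For general $f$ there is no limit equation whose solutions could be classified. We therefore turn a local Pohozaev identity into a differential inequality that holds at every centre and scale (§§2, 3, 5). The index step is made quantitative in §6.

The symmetrization in Lemma 5 is Delort's device [D], and the level-set estimate follows Talenti [T] and Brezis–Merle [BM]. Pohozaev identities after a conformal change of variables are used in [B]. The papers [HWZ, CLPZ] also combine local Pohozaev identities with exponential integrability. For their particular nonlinearities, their proofs contain lower bounds of the type in Theorem 1 along blow-up sequences on a fixed domain.

In §§2–4, constants without subscripts are absolute.

## 2. Two local estimates

Let $u\ge0$ solve $-\Delta u=f(u)$ in $B_4$, with $f\ge0$ continuous, and let $\int_{B_4}u\le\beta$. Let $\mu$ be the restriction of $f(u)\,dx$ to $B_3$. Testing the equation with a cut-off gives $\mu(B_3)\le C\beta$. Write
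$$u(y)=\frac1{2\pi}\int\log\frac6{|y-y'|}\,d\mu(y')+H(y). \tag{2.1}$$
The function $H$ is harmonic in $B_3$ with $\|H\|_{L^1(B_3)}\le C\beta$. Hence $|H|+|\nabla H|\le C\beta$ on $B_{5/2}$.

For a centre $x\in B_2$ and $r>0$, put
$$m(r)=\mu(B_r(x)),\qquad D(r)=r\int_{|y-x|\ge r}\frac{d\mu(y)}{|y-x|}+\beta r,\qquad E=m+D.$$
Since $E(r)=\int\min\{1,r/|y-x|\}\,d\mu+\beta r$, we have
$$rE'=D,\qquad m(kr)\le m(r)+kD(r)\ \ (k\ge1),\qquad E(r)\le C\beta\ \ (r\le1). \tag{2.2}$$
Also put
$$b(r)=C_1\beta+\frac1{2\pi}\int_r^1m(t)\,\frac{dt}t,$$
where $C_1$ is a large absolute constant. By (2.1), $u(x)\le b(0+)$.

**Lemma 5.** *Let $r\le\frac18$. Then*
$$E(r)^2\le8\pi\int_{B_{2r}(x)}F(u)+CD(r)E(r). \tag{2.3}$$
*Moreover, for every $s\in\mathbb R$ and every positive $\bar m\ge m(4r)$,*
$$|\{u>s\}\cap B_{2r}(x)|\le16\pi r^2\exp\Big(-\frac{4\pi(s-b(r))}{\bar m}\Big). \tag{2.4}$$

*Proof.* Let $X(y)=(y-x)\chi(|y-x|/r)$, where $\chi$ is smooth and nonincreasing, $\chi=1$ on $[0,1]$, and $\chi=0$ on $[2,\infty)$. Then $\operatorname{div}X\le2$. Integrating by parts, using (2.1) and symmetrizing, we get
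$$\int F(u)\operatorname{div}X=-\int X\cdot\nabla u\,d\mu=\frac1{4\pi}\iint k\,d\mu\,d\mu-\int X\cdot\nabla H\,d\mu,$$
where
$$k(y,y')=\frac{(X(y)-X(y'))\cdot(y-y')}{|y-y'|^2}.$$

We have $k=1$ if both points lie in $B_r(x)$, and $k=0$ if neither lies in $B_{2r}(x)$. In all other cases $|k|\le Cr/t$, where $t\ge r$ is the distance from $x$ to the farther point. Also $|X\cdot\nabla H|\le C\beta r\le CD(r)$. Therefore
$$m(r)^2\le8\pi\int_{B_{2r}(x)}F(u)+Cm(2r)D(r).$$
Since $m(2r)\le2E$ and $E^2\le m^2+2DE$, this proves (2.3).

Next let $u_1$ be the Green potential of $\mu$ in $B_{4r}(x)$, and put $a(s)=|\{u_1>s\}|$. The coarea formula and the isoperimetric inequality give
$$4\pi a(s)\le-a'(s)\,\mu(\{u_1>s\})\quad\text{for a.e. }s>0.$$
Hence $a(s)\le16\pi r^2e^{-4\pi s/\bar m}$. This bound is trivial for $s\le0$.

On $B_{2r}(x)$, (2.1) and the explicit Green function of the disc give
$$u-u_1\le C\beta+\frac1{2\pi}\int\log\frac{12}{\max\{|y'-x|,4r\}}\,d\mu(y')=C\beta+\frac1{2\pi}\int_{4r}^{12}m(t)\frac{dt}t\le b(r).$$
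This proves (2.4). ∎

## 3. Small $Q_f$ excludes concentration

In this section $f\in C[0,\gamma]$, and $f>0$ and $Q_f\le\Lambda$ on $(0,\gamma]$.

**Proposition 6.** *For every $\varepsilon>0$ there is $\Lambda_\varepsilon>0$, depending only on $\varepsilon$, with the following property. If $\Lambda\le\Lambda_\varepsilon$ and $0<u\le\gamma$ solves $-\Delta u=f(u)$ in $B_4$, then*
$$\int_{B_1}F(u)\le\varepsilon\Big(\int_{B_4}u\Big)^2.$$

We first record what the hypothesis says about $f$. For $\sigma>0$ define
$$\Theta_\sigma(s)=\frac{\sigma^2}{\Lambda}F(s)e^{-\sigma s},\qquad s_\sigma=\max\{s\in[0,\gamma]:\Theta_\sigma(s)\le2\},$$
$$g_\sigma(s)=e^{\sigma\min\{s,s_\sigma\}},\qquad T_\sigma=e^{\sigma s_\sigma}.$$

**Lemma 7.** *The number $s_\sigma$ depends continuously on $\sigma$, and on $(0,\gamma]$*
$$F\le\frac f{2\sigma}+\frac{C\Lambda}{\sigma^2}\Big(g_\sigma^{3/4}+\frac{g_\sigma^{9/8}\,T_\sigma^{-1/8}}{1+\sigma s_\sigma}\Big). \tag{3.1}$$

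*Proof.* We first show that $f(s)\le2\sigma F(s)$ implies $\Theta_\sigma(s)\le1$. Let $s'$ be the infimum of those $t\in(0,s]$ for which $f\le2\sigma F$ on $[t,s]$. On $(s',s]$, the bound $Q_f\le\Lambda$ gives
$$(\sqrt F)'(t)\le\tfrac12\sqrt\Lambda\,e^{\sigma t/2}.$$
Either $s'=0$ or $f(s')=2\sigma F(s')$. In both cases $\sqrt{F(s')}\le\sqrt\Lambda\,e^{\sigma s'/2}/(2\sigma)$. Integration yields $\sqrt{F(s)}\le\sqrt\Lambda\,e^{\sigma s/2}/\sigma$, as claimed.

Thus, wherever $\Theta_\sigma>1$, we have $f>2\sigma F$ and $(\log\Theta_\sigma)'>\sigma$. It follows that
$$\Theta_\sigma(s)>1\ \Longrightarrow\ f>2\sigma F\text{ and }\Theta_\sigma\text{ is strictly increasing on }[s,\gamma]. \tag{3.2}$$
In particular $\Theta_\sigma<2$ on $[0,s_\sigma)$ and $\Theta_\sigma>2$ on $(s_\sigma,\gamma]$. This gives the continuity of $s_\sigma$.

To prove (3.1) at $s$, put $\kappa=f(s)/(2\sigma F(s))$. We may assume $\kappa<1$. Then $s\le s_\sigma$, and
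$$F-\frac f{2\sigma}=\frac{\Lambda}{\sigma^{2}}\,g_\sigma\,(1-\kappa)\Theta_\sigma.$$
If $\Theta_{3\sigma/4}(s)\le1$, then $F(s)\le\frac{16}9\Lambda\sigma^{-2}g_\sigma^{3/4}$, and we are done.

Otherwise (3.2) gives $f>\frac32\sigma F$ on $[s,\gamma]$. Hence $\kappa>\frac34$ and $\Theta_\sigma(s)\le2e^{-\sigma(s_\sigma-s)/2}$. The inequality $Q_f(s)\le\Lambda$ reads $4\sigma^2\kappa^2F\le\Lambda e^{\kappa\sigma s}$, so also $\Theta_\sigma(s)\le e^{-(1-\kappa)\sigma s}$. Taking the geometric mean of these two bounds,
$$(1-\kappa)\Theta_\sigma(s)\le\frac{Ce^{-\sigma(s_\sigma-s)/4}}{1+\sigma s}\le\frac{Ce^{-\sigma(s_\sigma-s)/8}}{1+\sigma s_\sigma}.$$
This is (3.1). ∎

*Proof of Proposition 6.* Replacing $u$ and $f$ by $u/a$ and $f(a\,\cdot)/a$ preserves the bound on $Q_f$. So we may assume $\int_{B_4}u=1$ and use §2 with $\beta=1$.

Fix an absolute $\sigma_0>0$ with $\mu(B_3)\le4\pi/\sigma_0$. Then fix $\sigma_1=\sigma_1(\varepsilon)\ge\sigma_0$ with $\mu(B_3)/(2\sigma_1)\le\varepsilon/2$.

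Split $\{1<|x|<2\}$ into $\lceil\sigma_1/\sigma_0\rceil$ annuli of equal width $8r_1$. One of them, say $\{\,||x|-\varrho|<4r_1\}$, has mass at most $4\pi/\sigma_1$. Put $B=B_\varrho$ and
$$N(\sigma)=\sup_{\tau>0}\ \tau\,|\{x\in B:g_\sigma(u(x))>\tau\}|.$$
By Lemma 7, $\log g_\sigma$ is continuous in $\sigma$ in the supremum norm. Hence $N$ is continuous.

**Claim.** *There is $N_\varepsilon$, depending only on $\varepsilon$, such that $N(\sigma)\le N_\varepsilon$ if either $\sigma=\sigma_0$, or $\sigma\in[\sigma_0,\sigma_1]$ and $\Lambda(1+N(\sigma))\le1$.*

*Step 1: a mass bound at every centre.* Put $\eta=1/(1+s_\sigma)$. We show that, for an absolute $\delta\in(0,\frac14]$,
$$m(r)\le\frac{4\pi}\sigma+C_\varepsilon(\eta+r^\delta)\qquad\text{for all }x\in B,\ r>0. \tag{3.3}$$
This is clear if $\sigma=\sigma_0$ or $r\ge r_1$. If $r<r_1$ and $|x|>\varrho-2r_1$, it follows from the choice of the annulus.

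In the remaining case, $B_{2r}(x)\subset B$ for all $r\le r_1$. The definition of $N$ and the bound $g_\sigma\le T_\sigma$ give
$$\int_{B_{2r}(x)}g_\sigma(u)^{3/4}\le CN^{3/4}r^{1/2},\qquad\int_Bg_\sigma(u)^{9/8}\le9NT_\sigma^{1/8}.$$
Insert (3.1) into (2.3), and use $m(2r)\le E+D$ and $\Lambda(1+N)\le1$. We obtain
$$E^2\le\frac{4\pi}\sigma(E+D)+CDE+C_\varepsilon(\eta+r^{1/2}).$$

Let $Z=E-4\pi/\sigma$, so that $rZ'=D\ge0$. Where $Z>0$, division by $E>4\pi/\sigma$ gives
$$Z-C_\varepsilon\eta\le\delta^{-1}rZ'+C_\varepsilon r^{1/2},$$
with $\delta\le\frac14$ absolute. Where $Z\le0$ this inequality is trivial. Thus
$$\big(r^{-\delta}(Z-C_\varepsilon\eta)\big)'\ge-C_\varepsilon r^{-\delta-1/2}.$$
Integrating from $r$ to $r_1$ proves (3.3).

*Step 2: level sets.* Fix $0\le s\le s_\sigma$ and take $r=\frac18(1+s)^{-1/\delta}$. By (3.3) we can choose
$$\bar m=\frac{4\pi}\sigma+\frac{C_\varepsilon}{1+s}$$
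so that, at every centre in $B$,
$$m(4r)\le\bar m,\qquad b(r)\le C_\varepsilon+\frac{\bar m}{2\pi}\log\frac1r.$$

Let $\{x_j\}$ be a maximal $r$-separated subset of $B$. It has at most $Cr^{-2}$ points. The discs $B_{2r}(x_j)$ cover $B$, and the discs $B_{4r}(x_j)$ have bounded overlap.

At most $C_\varepsilon$ of these centres satisfy $m(4r)>\bar m/2$. By (2.4), each of them contributes at most $C_\varepsilon e^{-4\pi s/\bar m}$ to $|\{u>s\}\cap B|$. At each other centre, (2.4) applies with $\bar m/2$ and gives a contribution of at most $C_\varepsilon r^{-2}e^{-8\pi s/\bar m}$.

Since $4\pi s/\bar m\ge\sigma s-C_\varepsilon$, we conclude that
$$|\{u>s\}\cap B|\le C_\varepsilon\big(e^{-\sigma s}+(1+s)^{4/\delta}e^{-2\sigma s}\big)\le C_\varepsilon e^{-\sigma s}.$$
As $1\le g_\sigma\le e^{\sigma s_\sigma}$, the Claim follows.

*Step 3: continuity in $\sigma$.* Suppose $\Lambda(2+N_\varepsilon)\le1$. By the Claim, $N(\sigma_0)\le N_\varepsilon$, and on $[\sigma_0,\sigma_1]$ the function $N$ takes no value in $(N_\varepsilon,N_\varepsilon+1]$. Hence $N(\sigma_1)\le N_\varepsilon$. Integrating (3.1) with $\sigma=\sigma_1$ gives
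$$\int_{B_1}F(u)\le\frac\varepsilon2+C_\varepsilon\Lambda.$$
This is at most $\varepsilon$ for small $\Lambda$. ∎

## 4. A global inequality and the proof of Theorem 1

Let $\Omega$ be bounded and simply connected. Let $\varphi:\mathbb H\to\Omega$ be a conformal map from the upper half-plane. Write
$$y=\operatorname{Im}z,\qquad w=y^{-1/2},\qquad d\omega=y^{-2}dA,\qquad W=|\varphi'|^2,\qquad d(z)=\operatorname{dist}(\varphi(z),\partial\Omega).$$
Koebe's estimates state that $d\le2y|\varphi'|\le4d$ and $|\varphi''/\varphi'|\le3/y$. They imply
$$y^2W\le4R^2,\qquad-6wW\le\partial_y(y^{1/2}W)\le7wW. \tag{4.1}$$

For $z,z'\in\mathbb H$ put
$$K(z,z')=\frac{4yy'}{|z-\overline{z'}|^2}=\cosh^{-2}\frac{\rho(z,z')}2,$$
where $\rho$ is the hyperbolic distance. The Green function of $\mathbb H$ is $G=-\frac1{4\pi}\log(1-K)$, so $K\le4\pi G$. For a positive measure $\nu$, let $G\nu$ and $K\nu$ denote the potentials with these kernels, and put
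$$I(\nu)=\int w\,K\nu\,d\nu.$$

**Lemma 8.** *Let $\nu=\psi\,d\omega$ be a finite positive measure. Assume that $\psi$ is locally bounded, $\int w\psi^2d\omega<\infty$ and $I(\nu)<\infty$. Then*
$$\int y^{1/2}\,\partial_y(G\nu)\,d\nu\ge\frac{I(\nu)}{8\pi}, \tag{4.2}$$
*and this integral converges absolutely. Moreover,*
$$\int w\,(K\nu)^2\,d\omega\le8\pi^2I(\nu), \tag{4.3}$$
$$\frac1{d(z)^2}\int_{B_{d(z)/2}(\varphi(z))}(G\nu)\circ\varphi^{-1}\le C\,K\nu(z). \tag{4.4}$$

*Proof.* Differentiation gives
$$y^{1/2}\partial_yG(z,z')=\frac K{4\pi}\Big(y^{-1/2}-\frac{2y^{1/2}(y-y')}{|z-z'|^2}\Big).$$
On $\{|z-z'|\ge y/2\}$ this is bounded in absolute value by $Cw(z)K$, which is $\nu\otimes\nu$-integrable. On the complement it is bounded by $Cw(z)\,y/|z-z'|$. This is integrable there too, since $y\asymp y'$ and $\psi(z)\psi(z')\le\psi(z)^2+\psi(z')^2$.

We may therefore symmetrize. Since
$$\frac{2(y-y')(\sqrt y-\sqrt{y'})}{|z-z'|^2}\le\frac2{\sqrt y+\sqrt{y'}}\le\frac{w(z)+w(z')}2,$$
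we have
$$y^{1/2}\partial_yG+y'^{1/2}\partial_{y'}G\ge\frac{K}{8\pi}\big(w(z)+w(z')\big).$$
This proves (4.2).

Let $P_a(x)=a/(\pi(x^2+a^2))$. Then $K(z,\xi+is)=\frac{4\pi ys}{y+s}P_{y+s}(\operatorname{Re}z-\xi)$. From $P_a*P_{a'}=P_{a+a'}$ we obtain
$$\int_{\mathbb R}K(z,\xi+is)K(\xi+is,z')\,d\xi\le4\pi K(z,z')\,s^2\Big(\frac1{y+s}+\frac1{y'+s}\Big).$$
The integral of the right side against $s^{-5/2}ds$ over $(0,\infty)$ equals $4\pi^2K(z,z')(w(z)+w(z'))$. Integrating against $\nu\otimes\nu$ gives (4.3).

Finally, by the Schwarz–Pick lemma, the preimage of the disc in (4.4) lies in the hyperbolic disc $U$ of radius $\log3$ about $z$. On $U$, Koebe's estimates give $W\,dA\le Cd(z)^2d\omega$. So it suffices to show that
$$\int_UG(\cdot,z')\,d\omega\le CK(z,z').$$
If $\rho(z,z')\ge2$, this holds because $G(\cdot,z')\le CK(z,z')$ on $U$. If $\rho(z,z')<2$, the integral is bounded above and $K(z,z')$ is bounded below. ∎

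*Proof of Theorem 1.* We absorb $\lambda$ into $f$.

*Step 1: reduction to $u>0$.* Since $|f(u)|\le C_u|u|$, the Faber–Krahn inequality bounds the areas of the nodal domains of $u$ from below. So there are finitely many of them.

Suppose that a nodal domain $\Omega_1$, on which $u>0$ say, is not simply connected. Then it contains a Jordan curve whose interior $U\subset\Omega$ is not contained in $\Omega_1$. If $u\ge0$ in $U$, then $u$ is superharmonic and hence positive in $U$, which forces $U\subset\Omega_1$. So $u<0$ somewhere in $U$, and $U$ contains another nodal domain.

Repeating this produces nested curves and distinct nodal domains. The process must stop, and it stops at a simply connected nodal domain, whose inradius is at most $R$. We restrict to that domain and, if necessary, replace $(u,f)$ by $(-u,-f(-\,\cdot))$.

We may thus assume $u>0$. Let $\gamma=\max u$. Suppose for contradiction that $Q_f\le\Lambda$ on $(0,\gamma]$ and $\Lambda R^2<c_0$, where $c_0\le\frac1{64}$ is chosen below.

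Put $v=u\circ\varphi$ and $\nu=f(v)W\,dA=\psi\,d\omega$. The measure $\nu$ is finite, $-\Delta v=\nu$, and $v\to0$ at $\partial\mathbb H\cup\{\infty\}$. Hence $v=G\nu$.

*Step 2: integrability.* If $f'(0)>0$, then $Q_f(0+)=2f'(0)/e$. So in all cases $f(s)\le2\Lambda s$ for small $s>0$. By (4.1), $\psi\le v/8$ outside a compact set.

Let $\chi=\min\{w,n\}^{1/2}$, so that $|\nabla\chi|\le\chi/(4y)$. For $\tau>0$, the function $v_\tau=(v-\tau)_+$ has compact support. Hardy's inequality gives
$$\frac14\int\chi^2v_\tau^2\,d\omega\le\int|\nabla(\chi v_\tau)|^2dA\le\int\chi^2v_\tau\,d\nu+\frac1{16}\int\chi^2v_\tau^2\,d\omega.$$
Letting $\tau\to0$, we get
$$\frac3{16}\int\chi^2v^2d\omega\le\int\chi^2v\,d\nu\le C_u+\frac18\int\chi^2v^2d\omega.$$
The middle term is finite, and $C_u$ does not depend on $n$. Absorbing the last term and letting $n\to\infty$ gives $\int wv^2d\omega<\infty$.

Now $\psi\le C_uv$, $K\nu\le4\pi v$ and $F(v)Wy^2\le C_uv^2$. Therefore Lemma 8 applies, $0<I(\nu)<\infty$, and $\int wF(v)W\,dA<\infty$.

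*Step 3: a lower bound for $\int wF(v)W$.* On almost every vertical line, $y^{1/2}WF(v)$ has an integrable derivative and is integrable against $dy/y$. It therefore tends to $0$ at both ends of the line. By (4.2) and (4.1),
$$\frac{I(\nu)}{8\pi}\le\int y^{1/2}W\,\partial_y[F(v)]\,dA=-\int F(v)\,\partial_y(y^{1/2}W)\,dA\le6\int wF(v)W\,dA. \tag{4.5}$$

*Step 4: an upper bound.* Let $c_0\le\Lambda_\varepsilon$. Apply Proposition 6 to $x\mapsto u(\varphi(z)+d(z)x/8)$, whose nonlinearity is $(d(z)/8)^2f$. Together with (4.4), this gives
$$\int_{B_{d(z)/8}(\varphi(z))}F(u)\le C\varepsilon\,K\nu(z)^2\qquad\text{for all }z\in\mathbb H.$$
By Koebe's estimates, the preimage of this disc contains a hyperbolic disc of absolute radius about $z$. On that hyperbolic disc, $w\asymp w(z)$.

Multiply by $w(z)$ and integrate against $d\omega(z)$. Fubini's theorem and (4.3) give
$$\int wF(v)W\,dA\le C\varepsilon I(\nu).$$
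For a small absolute $\varepsilon$, this contradicts (4.5). ∎

## 5. Supercritical growth

*Proof of Theorem 2.* Constants in this proof depend only on $p$. Fix $q\in(2,p)$ and $\theta\in(2/q,1)$, and put $\kappa=p/(p-q)$. For $s\ge0$, $\sigma>0$ and $a\ge s_0$,
$$F(s)\le\frac{f(s)}{q\sigma}+e^{\sigma(s-a)}+F(\kappa a). \tag{5.1}$$
Indeed, if $s\ge\kappa a$ and $f(s)<q\sigma F(s)$, then (S) gives $\log F(s)\le q\sigma s/p\le\sigma(s-a)$.

We use §2 with nonlinearity $\lambda f$ and centre $0$. Let $\ell\ge1$ be chosen below, and put $L=\kappa\ell$. Suppose that $r\le\frac18$ and $b(r)\le\ell\beta$. Take
$$a=\ell\beta,\qquad\bar m=E+3D\ge m(4r),\qquad\sigma=4\pi\theta/\bar m.$$
By (2.4), $\int_{B_{2r}}e^{\sigma(u-a)}\le Cr^2$. Also $\lambda\le\lambda F(L\beta)\le1$ and $r\le D$. Hence (5.1) gives
$$\lambda\int_{B_{2r}}F(u)\le\frac{(E+3D)^2}{4\pi\theta q}+CD^2.$$
By (2.3),
$$E^2\le\frac2{\theta q}E^2+CDE.$$
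Since $\theta q>2$, we obtain $rE'\ge\delta E$ for some $\delta=\delta(p)>0$ independent of $\ell$.

Consequently, if $b\le\ell\beta$ on $[r,\frac18]$, then $E(t)\le C\beta t^\delta$ on that interval. This gives $b(r)\le C'\beta$, with $C'$ independent of $\ell$. We may assume $C'\ge1$ and $b(\frac18)\le C'\beta$.

Choose $\ell=2C'$. By continuity, $b\le\ell\beta$ on $(0,\frac18]$. Therefore $u(0)\le b(0+)\le L\beta$. ∎

*Proof of Theorem 3.* We use the notation of §4. We also use the fact that the torsion function of a simply connected domain is at most $CR^2$ [BC], that is, $G(W\,dA)\le CR^2$.

Let $\beta\ge s_0$ be a large constant depending only on $f$, and put $s_1=L\beta$. We require $F\le f$ on $[s_1,\infty)$, and one further lower bound on $\beta$ stated below.

Let $u\ge0$ be a solution and $v=u\circ\varphi$. Split $\lambda f(v)W\,dA=\nu_0+\nu_1$, where $\nu_1$ is the restriction to the relatively compact set $\{v>s_1\}$. Then $v=G\nu_0+G\nu_1$. If $\lambda R^2$ is small in terms of $f$ and $\beta$, the torsion bound, (4.1) and interior gradient estimates give
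$$G\nu_0+y|\nabla G\nu_0|\le1.$$
We may also assume $\lambda R^2F(s_1)\le1$.

At a point $z$ with $v(z)>s_1$, apply Theorem 2 to $u(\varphi(z)+d(z)\,\cdot/8)$. Together with (4.4), it gives
$$\beta<\frac{64}{d(z)^2}\int_{B_{d(z)/2}(\varphi(z))}u\le C+C\,K\nu_1(z),$$
with $C$ absolute. We take $\beta$ so large that this forces $K\nu_1(z)\ge64\pi$.

The function $\Phi=\lambda(F(v)-F(s_1))_+$ is Lipschitz and compactly supported, and $\Phi W\,dA\le\nu_1$. By (4.2) and (4.1),
$$8\int w\,d\nu_1\le\frac{I(\nu_1)}{8\pi}\le\int y^{1/2}W\,\partial_y\Phi\,dA-\int y^{1/2}\partial_y(G\nu_0)\,d\nu_1\le7\int w\,d\nu_1.$$
Hence $\nu_1=0$, which means that $u\le s_1$.

Any two nonnegative solutions therefore satisfy
$$\|u-\tilde u\|_\infty\le C\lambda R^2\max_{[0,s_1]}|f'|\ \|u-\tilde u\|_\infty.$$
They coincide when $\lambda R^2$ is small. ∎

## 6. Proof of Theorem 4

Constants now depend on $\Omega$ and $f$. We use two known results.

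**(a) Boundary monotonicity** ([FLN]; see [MMT, Proposition 2.1]). There is $\delta_0=\delta_0(\Omega)>0$ with the following property. For any nonnegative nondecreasing $C^1$ nonlinearity, every positive solution is strictly increasing along inward normal segments of length $\delta_0$.

**(b) Decomposition into annuli** [GNY]. Let $\nu$ be a finite nonatomic measure on $\mathbb R^2$, and let $n\ge1$. There are annuli $A_i=\{r_i\le|x-a_i|<R_i\}$, $1\le i\le n$, with $r_i\ge0$, such that $\nu(A_i)\ge c\,\nu(\mathbb R^2)/n$ and the doubled annuli $\{r_i/2\le|x-a_i|<2R_i\}$ are disjoint. Here $c>0$ is absolute.

Put $\mu=\lambda f(u)\,dx$ and $\Omega'=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>\delta_0/2\}$. Let $\gamma=u(x_0)=\max u$. By (a), with $\delta_0$ small,
$$\operatorname{dist}(x_0,\partial\Omega)\ge\delta_0,\qquad\mu(\Omega)\le C\mu(\Omega').$$

*Step 1: the index bounds the mass.* Apply (b) to $\nu=\lambda f'(u)1_{\Omega'}dx$ with $n=1+\operatorname{ind}u$. Take cut-offs equal to $1$ on $A_i$ and supported in the doubled annuli. Multiply them by a fixed function in $C_c^\infty(\Omega)$ that equals $1$ on $\Omega'$.

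This gives $n$ disjointly supported functions $\phi_i$ with $\int|\nabla\phi_i|^2\le C$. The second variation cannot be negative on all of them, so $\nu(A_i)\le C$ for some $i$. Hence $\nu(\Omega')\le Cn$, and
$$V:=1+\lambda\int_{\Omega'}\frac{f(u)^2}{1+F(u)}\le C(1+\operatorname{ind}u).$$
It remains to bound $\log(1/\lambda)$ and $\log\gamma$ by $CV$.

By (S),
$$\int_{\Omega'\cap\{u\ge s_0\}}\frac{\log F(u)}u\,d\mu\le V. \tag{6.1}$$
If $S\subset\Omega'$, $t\ge0$ and $\lambda|S|\le Ce^{-t}$, the Cauchy–Schwarz inequality gives
$$\mu\big(S\cap\{F(u)<e^{t/2}\}\big)\le Ce^{-t/4}V. \tag{6.2}$$

*Step 2: a lower bound at every scale.* Let $t_0=\log F(s_0)$, and let $h:[t_0,\infty)\to[s_0,\infty)$ be the inverse of $\log F$. Then $h$ is increasing and $t^{-1/p}h(t)$ is nonincreasing.

Fix $r_1\le\delta_0/8$ so small that $t_*=\log r_1^{-2}$ satisfies $t_*\ge2t_0$ and $h(t_*)\ge Ls_0$. Parametrize the radii $r\le r_1$ by
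$$t=\log\frac1{\lambda r^2}\ \ge\ t_1:=t_*+\log\frac1\lambda.$$
Let $\bar u(t)$ be the mean of $u$ over $\partial B_r(x_0)$, and let $M(t)=\mu(B_r(x_0))$. Then $\bar u'=M/(4\pi)$.

Take $\gamma_0\ge2Ls_0$. Apply Theorem 2 to $u(x_0+r\,\cdot)$ with $\beta=\min\{h(t),\gamma/2\}/L$. Since $u(x_0)>L\beta$, we must have $r^{-2}\int_{B_{4r}(x_0)}u>\beta$. Comparing $u$ at each point of $\partial B_r(x_0)$ with its mean over the disc of radius $5r$ about that point, superharmonicity gives
$$\bar u(t)\ge c\min\{h(t),\gamma\}\qquad(t\ge t_1). \tag{6.3}$$

*Step 3: the bound for $\lambda$.* By the maximum principle, $\gamma\le C\lambda f(\gamma)\le C\lambda F(2\gamma)/\gamma$. If $\gamma_0$ is large, this yields $F(2\gamma)\ge e^{t_1}$, that is, $2\gamma\ge h(t_1)$.

On $\{F(u)\ge e^{t_1/2}\}$ we have $\log F(u)/u\ge t_1/(2h(t_1))$. Green's formula and (6.1)–(6.3) therefore give
$$c\,h(t_1)\le\bar u(t_1)\le C\mu(\Omega)\le C\mu(\Omega')\le CV\Big(e^{-t_1/4}+\frac{h(t_1)}{t_1}\Big)\le CV\,\frac{h(t_1)}{t_1}.$$
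Consequently
$$\log\frac1\lambda\le t_1\le CV,\qquad\frac{\bar u(t_1)}{h(t_1)}\le CV,\qquad\log h(t_1)\le Ct_1\le CV. \tag{6.4}$$

*Step 4: the bound for $\gamma$.* Let $T=\log F(\gamma)$. If $T\le t_1$, then $\log\gamma\le CV$ by (6.4). Otherwise, integration by parts with (6.3) and (6.4) gives
$$\frac1{4\pi}\int_{t_1}^T\frac Mh\,dt=\Big[\frac{\bar u}h\Big]_{t_1}^T+\int_{t_1}^T\frac{\bar u\,h'}{h^2}\,dt\ge c\log\frac\gamma{h(t_1)}-CV. \tag{6.5}$$

For an upper bound, split $M(t)$ into its parts on $\{F(u)<e^{t/2}\}$ and on $\{F(u)\ge e^{t/2}\}$. By (6.2), the first part contributes at most $CV$ to $\int M/h\,dt$.

For the second part, let $s\ge s_0$ and $\tau=\log F(s)$. The monotonicity properties of $h$ give
$$\int_{t_0}^{2\tau}\frac{dt}{h(t)}\le\frac1s\int_0^\tau\Big(\frac\tau t\Big)^{1/p}dt+\frac\tau s\le\frac{3\log F(s)}s.$$
By Fubini's theorem and (6.1), the second part contributes at most $3V$.

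So the left side of (6.5) is at most $CV$. Together with (6.4), this gives $\log\gamma\le CV$. ∎
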